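\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{eg*}{Example}
\newtheorem*{rem*}{Remark}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sing}{Sing}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Vreg}{V_{\mathrm{reg}}}

\begin{document}
\title[The BMT inequality in Picard rank one]{Failure of the Bayer--Macr\`i--Toda inequality\\ in Picard rank one}
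\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the Bayer--Macr\`i--Toda (BMT) conjecture on the third Chern character of stable objects for three-folds of Picard rank one. The conjecture fails on simply connected three-folds with Picard group $\ZZ$, and it continues to fail when its constant $\frac16$ is replaced by any other constant. It also fails on a Calabi--Yau three-fold with $h^{1,1}=1$. Finally, on a three-fold of Picard rank one, we construct an ample stable vector bundle which violates the inequality even though it carries an MA-positive solution of the vector bundle Monge--Amp\`ere equation for every normalised volume form.
\end{abstract}
\maketitle

\section{\textbf{Introduction}}\label{sec:intro}

Let $E$ be a holomorphic vector bundle over a compact complex $n$-manifold with a volume form $\eta$. Pingali \cite{Pin20} proposed the vector bundle Monge--Amp\`ere (vbMA) equation
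\begin{equation}\label{eq:vbMA}
(i\Theta_h)^n=\eta\otimes\mathrm{Id}
\end{equation}
for a metric $h$ on $E$, hoping that it would do for higher Chern classes what the Hermitian--Einstein equation does for the Bogomolov--Gieseker inequality. The deformed Hermitian--Yang--Mills and $Z$-critical equations have been studied with related aims \cite{CXY18,DMS24}. Such a programme has two steps. Stability should produce a positively curved solution, and a positively curved solution should produce an inequality. Ballal and Pingali \cite{BP24} examined the preservation of positivity that the first step requires. Here we ask whether the inequality expected at the end is true.

On a polarised three-fold $(X,H)$, the expected inequality is the one conjectured by Bayer, Macr\`i and Toda \cite[Conjecture 1.3.1]{BMT14}. It involves a slope $\nu_{\alpha,\beta}$ depending on $\alpha>0$ and $\beta\in\mathbb R$ (see Section \ref{sec:tilt}), and says that a $\nu_{\alpha,\beta}$-stable object $E$ with $\nu_{\alpha,\beta}(E)=0$ satisfies
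\begin{equation}\label{eq:BMT}
\ch_3^\beta(E)\leq\frac{\alpha^2}{6}\,H^2\cdot\ch_1^\beta(E),\qquad\text{where }\ch^\beta=e^{-\beta H}\ch.
\end{equation}
This holds on $\PP^3$ \cite{Mac14}, on Fano three-folds of Picard rank one \cite{Li19}, and on abelian three-folds and their \'etale quotients \cite{MP16,BMS16}. Schmidt \cite{Sch17} found that it fails on the blow-up of $\PP^3$ at a point, and more counterexamples were given by Koseki \cite{Kos18} and by Martinez and Schmidt \cite{MS19}. These examples all contain a contractible divisor, and hence have Picard rank at least two. Martinez and Schmidt pointed out that in Picard rank one no counterexample was known, and that the analogous failure on surfaces cannot occur. A weaker inequality, with a correction term $\Gamma\cdot\ch_1^\beta(E)$ for a one-cycle $\Gamma$ depending on $X$, was proposed in \cite{BMSZ17} and has recently been proved by Li, Liu, Perry and Zhao \cite{LLPZ26}. As far as we know, the following case of the original conjecture has remained open. It has been used, for instance, to compute enumerative invariants of one-parameter Calabi--Yau three-folds \cite{AFKPS24}.

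\medskip
\textbf{Conjecture} (BMT in Picard rank one): \emph{Inequality \eqref{eq:BMT} holds on every smooth complex projective three-fold of Picard rank one.}
\medskip

We show (Theorem \ref{mainthm}) that this conjecture is false. Our main examples are simply connected and have $\Pic(X)=\ZZ H$. On them, \eqref{eq:BMT} fails by an arbitrarily large factor and at arbitrarily large $\alpha$. We also show that it fails on Braun's Calabi--Yau three-fold with Hodge numbers $(1,1)$ \cite{Bra12}. In both cases the offending object is a torsion sheaf, so we give a third example in which it is an ample vector bundle solving \eqref{eq:vbMA}.

Following \cite{MS19}, we look for a small surface with negative normal bundle. In Picard rank one every surface is ample, so no embedded surface will do. However, a surface that crosses itself often enough can have a \emph{normalisation} with negative normal bundle. One way to produce such a surface is to take a free quotient by a finite group that permutes many negative divisors. This gives the Calabi--Yau example, but it creates a fundamental group. To avoid that, we permute the divisors by the monodromy of the roots of a polynomial, and allow the roots to collide. The main difficulty is to keep the resulting space smooth in codimension three.

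It follows that the correction $\Gamma$ in \cite{LLPZ26} is necessary even when $X$ is simply connected with $\Pic(X)=\ZZ H$, and that it cannot be taken to be a universal multiple of $H^2$. On the analytic side, stability and the existence of MA-positive solutions of \eqref{eq:vbMA} for all volume forms do not together imply \eqref{eq:BMT}, even in Picard rank one. We do not settle the conjecture for three-folds that are both simply connected and Calabi--Yau.

\section{\textbf{Tilt-stability and the BMT inequality}}\label{sec:tilt}

This section contains the definitions, two criteria for stability, and the statement of the main theorem. We work over $\CC$ and use the normalisation of \cite{MS19}. Let $X$ be a smooth projective three-fold with an ample divisor $H$. Given $\beta\in\mathbb R$, put
$$v_j(E)=\frac{H^{3-j}\cdot\ch_j^\beta(E)}{H^3},\qquad 0\leq j\leq3.$$
Thus $v_0$ is the rank. Let $\mathcal F_\beta$ be the class of torsion-free sheaves whose Harder--Narasimhan factors (for slope stability) all have $v_1\leq0$. Let $\mathcal T_\beta$ be the class of sheaves whose Harder--Narasimhan factors of positive rank all have $v_1>0$. The complexes $E\in D^b(X)$ with $\mathcal H^{-1}(E)\in\mathcal F_\beta$, $\mathcal H^0(E)\in\mathcal T_\beta$ and no other cohomology form an abelian category $\Coh^\beta(X)$, on which $v_1\geq0$.

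\begin{defn*}[Tilt-stability]
For $\alpha>0$ and $E\in\Coh^\beta(X)$, let
$$\nu(E)=\nu_{\alpha,\beta}(E)=\frac{v_2(E)-\frac{\alpha^2}{2}v_0(E)}{v_1(E)},$$
with $\nu(E)=+\infty$ if $v_1(E)=0$. The object $E$ is $\nu_{\alpha,\beta}$-stable if $\nu(A)<\nu(E/A)$ for every non-zero proper subobject $A$ of $E$ in $\Coh^\beta(X)$.
\end{defn*}

In this notation, \eqref{eq:BMT} reads $6v_3\leq\alpha^2v_1$. We need two standard facts. First, a subobject $A$ of a sheaf $F\in\mathcal T_\beta$ is itself a sheaf in $\mathcal T_\beta$, and the long exact cohomology sequence gives an exact sequence of sheaves
\begin{equation}\label{eq:sub}
0\to K\to A\to F'\to0,\qquad K\in\mathcal F_\beta,\quad F'\subset F.
\end{equation}
If $A\neq0$ then $F'\neq0$, because $\mathcal T_\beta\cap\mathcal F_\beta=0$. Second,
\begin{equation}\label{eq:bog}
2v_2(A)\leq v_1(A)^2\quad\text{for every torsion-free }A\text{ in }\mathcal T_\beta\text{ or in }\mathcal F_\beta.
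\end{equation}
Indeed, the Bogomolov--Gieseker inequality and the Hodge index theorem give $2v_0v_2\leq v_1^2$ for each Harder--Narasimhan factor. These factors have $v_0\geq1$, and their values of $v_1$ have the same sign.

Let $F\in\mathcal T_\beta$ be a sheaf with $\nu(F)=0$. We shall prove stability by checking the following condition, which clearly implies it.
\begin{itemize}
\item[$(\star)$] Every non-zero subobject $A$ of $F$ in $\Coh^\beta(X)$ either has $\nu(A)<0$ or is a subsheaf of finite colength.
\end{itemize}

The first criterion is a version of the bound on walls used in \cite[Section 3]{MS19}. We give a direct proof.

\begin{lem}\label{lem:torsion}
Let $F$ be a torsion-free sheaf of rank one on an integral surface in $X$, regarded as a sheaf on $X$, and choose $\beta$ so that $v_2(F)=0$. If $\alpha>v_1(F)/2$, then $F$ satisfies $(\star)$.
\end{lem}
\begin{proof}
Let $A\neq0$ be a subobject and consider \eqref{eq:sub}. The support of $F/F'$ has dimension at most one. Hence $v_1(F')=v_1(F)$ and $v_2(F')\leq0$, with equality only if $F'$ has finite colength. This settles the case $K=0$.

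Suppose that $K\neq0$. Then $v_0(A)\geq1$ and
$$v_1(A)+|v_1(K)|=v_1(F).$$
The torsion subsheaf of $A$ injects into $F$. If it were non-zero it would have $v_1=v_1(F)$, and then $A\in\mathcal T_\beta$ would give $v_1(A)>v_1(F)$. So $A$ is torsion-free. Since $v_2(A)\leq v_2(K)$, applying \eqref{eq:bog} to both $A$ and $K$ gives
$$2v_2(A)\leq\min\big(v_1(A),|v_1(K)|\big)^2\leq v_1(F)^2/4<\alpha^2.$$
Therefore $\nu(A)<0$.
\end{proof}

The second criterion concerns \'etale covers, whose compatibility with tilt-stability was exploited in \cite{BMS16}.

\begin{lem}\label{lem:descent}
Let $\rho:Y\to X$ be an \'etale Galois cover with group $G$, and polarise $Y$ by $\rho^*H$. Let $F\in\mathcal T_\beta$ be a sheaf on $Y$ with $\nu(F)=0$ that satisfies $(\star)$. Suppose that $\Hom(F',g^*F)=0$ whenever $g\neq1$ and $F'\subset F$ has finite colength. Then $v_j(\rho_*F)=|G|\,v_j(F)$, and $\rho_*F$ satisfies $(\star)$.
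\end{lem}
\begin{proof}
Pull-back by $\rho$ preserves the numbers $v_j$ and Harder--Narasimhan filtrations. It therefore gives an exact functor $\Coh^\beta(X)\to\Coh^\beta(Y)$. We have $\rho^*\rho_*F=\bigoplus_g g^*F$, which proves the first claim.

Let $A\neq0$ be a subobject of $\rho_*F$ with $\nu(A)\geq0$. Intersecting with partial sums, we obtain a filtration of $\rho^*A$ whose factors are subobjects $A_g$ of $g^*F$. Each non-zero $A_g$ has $\nu(A_g)\leq0$. Hence each has $\nu(A_g)=0$, and is a subsheaf of finite colength. Some projection $\rho^*A\to g^*F$ is non-zero, so all of them are non-zero by $G$-invariance. Thus, for each $g$, some $A_{g'}$ has a non-zero map to $g^*F$, and the hypothesis forces $g'=g$. So every $A_g$ is non-zero, and $(\rho_*F)/A$ is a sheaf of finite length.
\end{proof}

Recall from \cite{Pin20,BP24} that a metric $h$ on a bundle $E$ over a three-fold is \emph{MA-positive} if, at every point,
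\begin{equation}\label{eq:MApos}
\sum_{j=0}^{2}\Tr\big(ia\wedge(i\Theta_h)^j\wedge a^{*}\wedge(i\Theta_h)^{2-j}\big)>0
\end{equation}
for all non-zero $\mathrm{End}(E)$-valued $(1,0)$-forms $a$. We call a volume form $\eta$ \emph{normalised} if $\rk(E)\int\eta=(2\pi)^3\,3!\ch_3(E)$. This condition is necessary for \eqref{eq:vbMA}. We can now state our result.

\begin{thm}\label{mainthm}
~\\
(1) For every $C>0$ there are a simply connected smooth projective three-fold $X$ with $\Pic(X)=\ZZ H$, real numbers $\alpha>C$ and $\beta$, and a $\nu_{\alpha,\beta}$-stable sheaf $F$ with $\nu_{\alpha,\beta}(F)=0$, such that
$$\ch_3^\beta(F)>C\alpha^2\,H^2\cdot\ch_1^\beta(F).$$
(2) Inequality \eqref{eq:BMT} fails on a smooth projective Calabi--Yau three-fold with finite fundamental group and $h^{1,1}=1$.\\
(3) There is a smooth projective three-fold with $b_2=1$ on which \eqref{eq:BMT} fails for an ample, slope-stable vector bundle. This bundle has a smooth MA-positive solution of \eqref{eq:vbMA} for every normalised volume form.
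\end{thm}

\begin{rem*}
The construction of Bridgeland stability conditions in \cite{BMT14} needs only the weaker inequality $v_3<\frac32\alpha^2v_1$. Part (1) disproves this as well, and so does the example in part (2).
\end{rem*}

\section{\textbf{Simply connected three-folds}}\label{sec:simply}

Throughout this section we fix integers $k\geq4$ and $d\geq3$, and put
$$l=k+1,\qquad n=k+l,\qquad\tau=nd,\qquad\sigma=kl(d-1).$$
Note that $n$ is odd, $kl$ is even, and $\gcd(k,n)=1$. Part (1) of Theorem \ref{mainthm} follows from the next statement.

\begin{prop}\label{prop:main}
There are a simply connected smooth projective three-fold $X$ with $\Pic(X)=\ZZ H$ and $H$ ample, a smooth connected projective surface $\Sigma$, and a finite morphism $\phi:\Sigma\to X$ which is birational onto its image, with the following property. If $\cN=\phi^*T_X-T_\Sigma$ is the virtual normal bundle, then
$$\phi_*[\Sigma]=\tau H,\qquad c_1(\cN)=(\tau-\sigma)\phi^*H,\qquad\int_\Sigma c_2(\cN)=\sigma\int_\Sigma\phi^*H^2.$$
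\end{prop}

\begin{proof}[Proof of Theorem \ref{mainthm}(1)]
Let $F=\phi_*\cO_\Sigma$ and $\beta=(\sigma-\tau)/2$. By the Grothendieck--Riemann--Roch theorem,
$$\ch^\beta(F)=\phi_*\Big(e^{c_1(\cN)/2}\td(\cN)^{-1}\Big)=\phi_*\Big(1+\frac{c_1(\cN)^2-2c_2(\cN)}{24}\Big).$$
Hence
\begin{equation}\label{eq:chF}
v_0(F)=v_2(F)=0,\qquad v_1(F)=\tau,\qquad\frac{v_3(F)}{v_1(F)}=\frac{(\sigma-\tau)^2-2\sigma}{24}.
\end{equation}
By Lemma \ref{lem:torsion}, $F$ is stable for all $\alpha>\tau/2$. Take $d=3$ and $\alpha=\tau=6k+3$. Since $\sigma=2k(k+1)$, both $\alpha$ and $v_3/(\alpha^2v_1)$ tend to infinity with $k$.
\end{proof}

\begin{eg*}
For $k=4$ and $d=12$ we have $\tau=108$ and $\sigma=220$. The sheaf $F$ is stable at $(\alpha,\beta)=(55,56)$, and there $6v_3/v_1=3026>55^2$.
\end{eg*}

We turn to the proof of Proposition \ref{prop:main}. The three-fold will be a general complete intersection in the projectivisation of an explicit affine cone $V$.

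Let $\cM_m$ be the affine space of monic polynomials of degree $m$ in a variable $z$, and let $\cP_m$ be the space of polynomials of degree less than $m$. For a monic polynomial $p$ and any polynomial $f$, let $N_p(f)$ be the determinant of multiplication by $f$ on $\CC[z]/(p)$. This is the resultant, that is, the product of the values of $f$ at the roots of $p$. If $c$ is also monic, then $N_p(c)=(-1)^{\deg p\deg c}N_c(p)$.

\begin{defn*}
Let $V$ be the closure in $\cM_n\times\cP_n\times\cP_n\times\CC$ of
$$U=\{(p,a,b,t):\ t\neq0,\quad ab\equiv t\bmod p,\quad N_p(a)=t^k\},$$
with its reduced structure. Let $\partial V=V\cap\{t=0\}$, and let $\Vreg$ be the smooth locus of $V$.
\end{defn*}

The last equation may be replaced by $N_p(b)=t^l$, so the roles of $(a,k)$ and $(b,l)$ are symmetric. The projection to $(p,a)$ makes $U$ an \'etale cover of $\{N_p(a)\neq0\}$. Thus $U$ is smooth over $\cM_n$, of relative dimension $n$.

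Near a polynomial $p$ with simple roots, we use the roots $z_1,\dots,z_n$ and the values $x_i=a(z_i)$, $y_i=b(z_i)$ as coordinates. In these coordinates the fibre of $U$ is the connected torus
$$T=\{(x,y,t):\ x_1y_1=\dots=x_ny_n=t\neq0,\quad x_1\cdots x_n=t^k\}.$$
It follows that $V$ is irreducible of dimension $2n$. On $T$, and therefore on its closure,
\begin{equation}\label{eq:binom}
\prod_{i\notin I}x_i=\prod_{i\in I}y_i\qquad\text{for all }I\subset\{1,\dots,n\}\text{ with }|I|=k.
\end{equation}

\begin{rem*}
The closure of $T$ has one boundary divisor for each such $I$, and the monodromy of the roots joins these $\binom nk$ divisors into one. The space $\{N_p(a)\neq0\}$ is the space of based rational maps \cite{Seg79}, and is also the universal centraliser of $GL_n$. A different fibrewise toric compactification of the universal centraliser is studied in \cite{Bal23}.
\end{rem*}

To say that a polynomial variable $f$ has \emph{weight} $w$ will mean that $\lambda\in\CC^*$ acts by $f(z)\mapsto\lambda^wf(z/\lambda)$, so that the coefficient of $z^j$ has weight $w-j$. We give $p,a,b,t$ the weights $n,kd,ld,\tau$ respectively. This action preserves $V$, and all coordinates have positive weight because $d\geq3$. In particular, $\partial V$ contains the origin $(z^n,0,0,0)$. So $\partial V$ is non-empty, of pure dimension $2n-1$.

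At a point of $V$, let $\rk a=n-\deg\gcd(p,a)$ be the dimension of the ideal generated by $a$ in $\CC[z]/(p)$, and define $\rk b$ likewise. The ring $\CC[z]/(p)$ has only finitely many ideals. Hence, for fixed $p$,
\begin{equation}\label{eq:count}
\dim\{(a,b):\ \rk a\leq i,\ \rk b\leq j\}\leq i+j.
\end{equation}

\begin{lem}\label{lem:fibres}
On $\partial V$ we have $\rk a\leq l$ and $\rk b\leq k$, and $\rk a=l$ if and only if $\rk b=k$. Every fibre of $\partial V\to\cM_n$ has dimension at most $n-1$.
\end{lem}
\begin{proof}
Regard $a$ and $b$ as $n\times n$ matrices acting on $\CC[z]/(p)$. On $U$ we have $b=ta^{-1}$ and $\det a=t^k$. By Jacobi's identity, each $j\times j$ minor of $a$ equals $\pm t^{j-l}$ times the complementary $(n-j)\times(n-j)$ minor of $b$. For $j=l+1$, $l-1$ and $l$, we clear denominators, extend these identities to $V$ and set $t=0$. This proves the first sentence.

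A fibre of $\partial V$ therefore lies in a finite union of linear spaces $\mathfrak a\times\mathfrak b$, where $\mathfrak a$ and $\mathfrak b$ are ideals of dimensions at most $l$ and $k$. If the fibre had dimension $n$, it would contain such a space with $\dim\mathfrak a=l$. It would then contain a point with $\rk a=l$ and $b=0$, which is impossible.
\end{proof}

The following lemma is the key step. Its proof uses one step of the Euclidean algorithm to solve the equations of $V$.

\begin{lem}\label{lem:smooth}
The variety $V$ is smooth at every point where $\rk b\geq k-1$ or $\rk a\geq l-1$. Consequently $\dim\Sing V\leq2n-4$.
\end{lem}
\begin{proof}
The second claim follows from the first and \eqref{eq:count}. By symmetry, it suffices to treat points with $\rk b\geq k-1$. Put $m=l+1$, and consider
\begin{gather*}
\mathcal Q=\{(p,u,c,f,t)\in\cM_n\times\cP_n\times\cM_m\times\cP_n\times\CC:\ N_p(u)\neq0\},\\
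\Phi(p,u,c,f,t)=(p,\ u^{-1}f,\ uc,\ t),
\end{gather*}
where products and inverses are taken modulo $p$.

The map $\Phi$ is a submersion. Indeed, $f\mapsto u^{-1}f$ is a linear isomorphism. Moreover, $(\dot u,\dot c)\mapsto c\dot u+u\dot c$ maps onto $\CC[z]/(p)$, because $u$ is a unit and every polynomial is a multiple of $c$ plus an element of $\cP_m$.

The image of $\Phi$ contains every point with $\rk b\geq k-1$. At such a point $\deg\gcd(p,b)\leq m$, so there is a $c\in\cM_m$ with $\gcd(p,c)=\gcd(p,b)$. Then $b$ and $c$ generate the same ideal of the Artinian ring $\CC[z]/(p)$, and hence differ by a unit. It is therefore enough to show that $\Phi^{-1}(V)$, which is the closure of $\Phi^{-1}(U)$ in $\mathcal Q$, is smooth.

Write $p=qc-r$ with $q\in\cM_{n-m}$ and $r\in\cP_m$, and put $w=N_p(u)$. The condition $fc\equiv t\bmod p$ means that $fc=pe+t$ for a unique $e\in\cP_m$. Replacing $f$ by $e$ identifies the closed subset of $\mathcal Q$ where this condition holds with
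$$\{(q,r,u,c,e,t):\ w\neq0,\quad re\equiv t\bmod c\}.$$
Since $n$ is odd, $N_p(c)=(-1)^{nm}N_c(-r)=N_c(r)$. So the remaining equation of $\Phi^{-1}(U)$ is $wN_c(r)=t^{m-1}$. When $t\neq0$ we have $N_c(r)N_c(e)=t^m\neq0$, and this equation is equivalent to $N_c(e)=wt$.

Let $e^\sharp\in\cP_m$ be the adjugate of $e$ in $\CC[z]/(c)$. By the Cayley--Hamilton theorem, it depends polynomially on $(c,e)$ and satisfies $ee^\sharp\equiv N_c(e)\bmod c$. We have shown that $\Phi^{-1}(U)$ is the locus $t\neq0$ in the closed set
$$\mathcal V=\{\,t=N_c(e)/w,\quad r=e^\sharp/w\,\}.$$
Regarding $w$ as an additional coordinate and eliminating $t$ and $r$, we get
$$\mathcal V\cong\{(q,c,e,w,u):\ w\neq0,\quad N_{qc-e^\sharp/w}(u)=w\}.$$
The left side of this last equation is homogeneous of degree $n$ in $u$, and is non-zero on $\mathcal V$. By Euler's identity, its derivative in $u$ is non-zero. Hence $\mathcal V$ is smooth, and its projection to $(q,c,e,w)$ is a submersion. In particular, the locus $N_c(e)\neq0$ is dense in $\mathcal V$. Thus $\Phi^{-1}(V)=\mathcal V$.
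\end{proof}

Next we normalise the boundary. Consider
\begin{gather*}
\mathbb A=\{(p_1,p_2,a',b')\}=\cM_k\times\cM_l\times\cP_l\times\cP_k\cong\CC^{2n},\\
S=\{N_{p_2}(a')=N_{p_1}(b')\}\subset\mathbb A,\\
\phi(p_1,p_2,a',b')=(p_1p_2,\ p_1a',\ p_2b',\ 0).
\end{gather*}
We give $p_1,p_2,a',b'$ the weights $k,\ l,\ k(d-1),\ l(d-1)$. Then all coordinates of $\mathbb A$ have positive weight, and the equation of $S$ has weight $\sigma$. The map $\phi$ is equivariant and only the origin maps to the origin, so $\phi$ is finite.

\begin{lem}\label{lem:boundary}
~\\
(1) $S$ is irreducible, and $\dim\Sing S\leq2n-4$.\\
(2) $\phi$ maps $S$ birationally onto $\partial V$, and $t$ vanishes to order one along $\partial V$.\\
(3) The smooth loci of $V$ and $S$ carry nowhere vanishing holomorphic forms of top degree, of weights $n+\tau$ and $n+\sigma$ respectively.
\end{lem}
\begin{proof}
(1) The two resultants involve disjoint sets of variables. Each is a reduced weighted homogeneous polynomial, so its critical locus has codimension at least two. The singular locus of $S$ lies in the product of these two critical loci, which gives the bound. Thus the hypersurface $S$ is normal. It is also a cone, hence connected, and so it is irreducible.

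(2) Call a point of $\partial V$ \emph{ordinary} if $p$ has simple roots, $\rk a=l$ and $\rk b=k$. By Lemma \ref{lem:fibres} and \eqref{eq:count}, the other points form a set of dimension at most $2n-2$. So the ordinary points are dense in $\partial V$.

At an ordinary point there is a set $I$ with $|I|=k$ such that $y_i\neq0$ exactly for $i\in I$, and $x_i\neq0$ exactly for $i\notin I$. The point has a unique preimage in $\mathbb A$, for which $p_1=\prod_{i\in I}(z-z_i)$. Equation \eqref{eq:binom} reads $N_{p_2}(p_1a')=N_{p_1}(p_2b')$. Since $kl$ is even, $N_{p_2}(p_1)=N_{p_1}(p_2)\neq0$, and so the preimage lies in $S$. Hence $\partial V\subset\phi(S)$. As $S$ is irreducible of dimension $2n-1$, equality holds and $\phi|_S$ is birational onto $\partial V$.

Near an ordinary point, $V$ is given by \eqref{eq:binom} for this $I$, together with $x_i=t/y_i$ for $i\in I$ and $y_i=t/x_i$ for $i\notin I$. So $t$, the roots $z_i$, and any $n-1$ of the $n$ units appearing in \eqref{eq:binom} are local coordinates on $V$. In particular, $t$ vanishes to order one.

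(3) Let $dp$ and $da$ be the standard volume forms on $\cM_n$ and $\cP_n$. The form $\Omega=dp\wedge da/N_p(a)$ is nowhere zero on $U$, and its weight is
$$\tfrac{n(n+1)}2+\big(nkd-\tfrac{n(n-1)}2\big)-nkd=n.$$
Where $p$ has simple roots, the Vandermonde factors in $dp$ and $da$ cancel, and $\Omega=\pm\bigwedge_idz_i\wedge\bigwedge_id\log x_i$. Near an ordinary point, each $x_i$ is a Laurent monomial in $t$ and the $n-1$ chosen units. Hence $\Omega$ has a pole of order exactly one along $\partial V$, and $t\Omega$ is the required form on $\Vreg$.

The weights of the coefficients of $p_2$ and $a'$ add up to $l+\sigma$, and those of $p_1$ and $b'$ add up to $k+\sigma$. So the Poincar\'e residue form on $S$ has weight $(n+2\sigma)-\sigma=n+\sigma$.
\end{proof}

\begin{lem}\label{lem:topology}
The manifold $\Vreg$ is simply connected, and $\Pic(\Vreg)=0$.
\end{lem}
\begin{proof}
Let $U'\subset U$ be the locus where $p$ has simple roots. It is Zariski open and dense in $\Vreg$, so $\pi_1(U')\to\pi_1(\Vreg)$ is onto. Now $U'$ is a fibre bundle with fibre $T$ and with the section $a=b=t=1$. So $\pi_1(U')$ is generated by loops in the section and loops in $T$. The section extends over all of $\cM_n\cong\CC^n$ inside $U$, so loops of the first kind are contractible in $U$. The group
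$$\pi_1(T)=\Big\{(v,s)\in\ZZ^n\times\ZZ:\ \sum v_i=ks\Big\}$$
is generated by the vectors $(\mathbf 1_I,1)$ with $|I|=k$. The loop corresponding to $I$ bounds the disc
$$(x_i,y_i)=(t,1)\text{ for }i\in I,\qquad(x_i,y_i)=(1,t)\text{ for }i\notin I,\qquad|t|\leq1,$$
which lies in $\Vreg$ by Lemma \ref{lem:smooth}. Hence $\pi_1(\Vreg)=1$.

Let $W=\{(p,[a]):N_p(a)\neq0\}\subset\cM_n\times\PP^{n-1}$. The map $U\to W$ is a principal bundle for the group $\{(s,t)\in(\CC^*)^2:s^n=t^k\}$, which is isomorphic to $\CC^*$ because $\gcd(k,n)=1$. Therefore $\Pic(W)\to\Pic(U)$ is onto. The group $\Pic(W)$ is generated by $\cO(-1)$, whose pull-back to $U$ is trivialised by $a$. So $\Pic(U)=0$. It follows that $\Pic(\Vreg)$ is generated by the prime divisor $\partial V\cap\Vreg$, and this is the divisor of $t$ by Lemma \ref{lem:boundary}.
\end{proof}

The class $c_2(\cN)$ will count the points where $\phi$ is not an immersion. For an irreducible invariant subvariety $B$ of a positively graded affine space, write $\PP(B)=(B\setminus0)/\CC^*$. Let $\deg B\in\mathbb Q$ be the top self-intersection of the $\mathbb Q$-line bundle $\cO(1)$ on $\PP(B)$. Let $R\subset S$ be the locus where $p_1,p_2,a',b'$ have a common root.

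\begin{lem}\label{lem:pinch}
The variety $R$ is irreducible of codimension two in $S$, and $\deg R=\sigma\deg S$. On the smooth locus of $S$, the degeneracy scheme of $d(\phi|_S)$ has support $R$ and is generically reduced.
\end{lem}
\begin{proof}
Multiplying four polynomials of one lower degree by $z-\zeta$ gives a finite birational equivariant map $\CC^{2n-3}\to R$. The weights of $\CC^{2n-3}$ are obtained from those of $\mathbb A$ by deleting $k,\ l,\ k(d-1),\ l(d-1)$ and inserting the weight $1$ of $\zeta$. The four deleted weights have product $\sigma^2$. The actions on $R$ and $S$ are generically free, since there are coordinates of weight one. So, if $\Pi$ is the product of all the weights of $\mathbb A$, then $\deg R=\sigma^2/\Pi$ and $\deg S=\sigma/\Pi$.

A non-zero vector in the kernel of $d\phi$ satisfies
$$\dot p_1p_2+p_1\dot p_2=0,\qquad\dot p_1a'+p_1\dot a'=0,\qquad\dot p_2b'+p_2\dot b'=0.$$
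Then $h=\dot p_1/p_1=-\dot p_2/p_2$ is a non-zero rational function vanishing at infinity, so it has a pole. The products $hp_1$, $hp_2$, $ha'$, $hb'$ are all polynomials, so this pole is a common root. Thus the degeneracy locus is contained in $R$.

Now work near a general point of $R$. Let $z_1,\dots,z_k$ and $w_1,\dots,w_l$ be the roots of $p_1$ and $p_2$, numbered so that $z_1=w_1$ at that point. Put $q=(z-z_1)(z-w_1)$ and $\delta=z_1-w_1$. Then
$$a\equiv\xi\,(z-z_1),\qquad b\equiv\xi'\,(z-w_1)\pmod q,$$
where $\xi$ is a unit times $a'(w_1)$ and $\xi'$ is a unit times $b'(z_1)$. The equation of $S$ is $\prod_ja'(w_j)=\prod_ib'(z_i)$, and all the factors with $i,j>1$ are units. So on $S$, $\xi'$ is a unit times $\xi$. Let $\theta$ be the list consisting of $z_1+w_1$ and of $z_i,\ w_j,\ b(z_i),\ a(w_j)$ for $i,j>1$. Then $(\theta,\xi,\delta)$ are local coordinates on $S$.

On the target we use the following local coordinates: $t$, the sum of the roots of $q$, the discriminant of $q$, the other roots of $p$, the values of $a$ and $b$ at those roots, and the coefficients of $a$ and $b$ modulo $q$ in the basis $1,\ z-\frac{z_1+w_1}2$. Up to constant factors, the non-zero components of $\phi$ are then
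$$(\theta,\ \xi,\ \delta^2,\ \xi\delta,\ \xi',\ \xi'\delta).$$
The ideal of maximal minors of $d(\phi|_S)$ is generated by the $\delta$-derivatives of the last four components. This is the ideal $(\delta,\xi)$ of $R$.
\end{proof}

We use two Lefschetz theorems.
\begin{itemize}
\item A general hyperplane section of a smooth connected quasi-projective variety of dimension at least three has the same fundamental group as the variety \cite[Part II, 1.2]{GM88}.
\item On a normal projective variety of dimension at least four, restriction to a general member of an ample base-point-free linear system is an isomorphism of divisor class groups \cite[Theorem 1]{RS06}.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The coefficients of $p$ have weights $1,\dots,n$. So at a point fixed by a non-trivial root of unity, at least $(n+1)/2\geq5$ of them vanish. All fibres of $V\to\cM_n$ have dimension at most $n$. Hence $\CC^*$ acts freely on $V$ outside a closed set of dimension at most $2n-5$. Let $V^\circ$ be obtained from $V$ by removing this set, $\Sing V$ and $\phi(\Sing S)$. By Lemmas \ref{lem:smooth} and \ref{lem:boundary}, $V\setminus V^\circ$ has codimension at least four.

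The projective variety $Z=\PP(V)$ has dimension $2n-1$. It contains the smooth open set $Z^\circ=V^\circ/\CC^*$, whose complement has dimension at most $2n-5$. Let $H=\cO(1)$ be the line bundle on $Z^\circ$ whose sections are the functions of weight one. By Lemma \ref{lem:topology}, $V^\circ$ is simply connected and has trivial Picard group. Hence $Z^\circ$ is simply connected, and $\Pic(Z^\circ)$ is generated by $H$.

Embed $Z$ by $\cO(M)$ for a sufficiently divisible $M$, and let $X$ be the intersection of $2n-4$ general hyperplane sections. Then $X\subset Z^\circ$, so $X$ is a smooth projective three-fold on which $H$ is ample. Repeated use of the first Lefschetz theorem, starting from $Z^\circ$, gives $\pi_1(X)=1$. The normalisation of $Z$ has class group $\Pic(Z^\circ)$, and its general sections are again normal. Repeated use of the second theorem therefore gives $\Pic(X)=\ZZ H$.

Let $\Sigma$ be the preimage of $X$ in $\PP(S)$. It lies in the smooth variety $P^\circ=(S\cap\phi^{-1}(V^\circ))/\CC^*$. By Bertini's theorems and Lemma \ref{lem:boundary}, $\Sigma$ is a smooth connected surface which maps finitely and birationally onto the divisor $\{t=0\}\in|\tau H|$.

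The normal bundle of $\Sigma$ in $P^\circ$ is the pull-back of that of $X$ in $Z^\circ$. So $\cN$ is the restriction of $\phi^*T_{Z^\circ}-T_{P^\circ}$. By Lemma \ref{lem:boundary}(3), $K_{Z^\circ}=-(n+\tau)H$ and $K_{P^\circ}=-(n+\sigma)\phi^*H$. Hence $c_1(\cN)=(\tau-\sigma)\phi^*H$.

Dividing by $\CC^*$ does not change the degeneracy scheme of $d\phi$. By Lemma \ref{lem:pinch} and the Thom--Porteous formula \cite[Theorem 14.4]{Ful98}, $c_2(\phi^*T_{Z^\circ}-T_{P^\circ})$ is the class of $\PP(R)\cap P^\circ$. Therefore
$$\int_\Sigma c_2(\cN)=M^{2n-4}\deg R=\sigma M^{2n-4}\deg S=\sigma\int_\Sigma\phi^*H^2,$$
as required.
\end{proof}

\section{\textbf{A Calabi--Yau three-fold}}\label{sec:CY}

We begin by recalling Braun's three-fold. Let $\Delta$ be the $24$-cell, that is, the convex hull of the vectors $\pm e_i\pm e_j$ ($i\neq j$) in the lattice $D_4=\{x\in\ZZ^4:\sum x_i\text{ is even}\}$. It is a self-dual reflexive polytope with $24$ octahedral facets. Let $\PP_\Delta$ be the toric four-fold whose anticanonical polytope is $\Delta$. For general $\varphi\in\CC$, let $Y\subset\PP_\Delta$ be the anticanonical hypersurface
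$$\varphi+\sum_{m\text{ a vertex of }\Delta}\chi^m=0.$$
Braun \cite[Sections 3 and 4]{Bra12} proves the following. The three-fold $Y$ is smooth and misses the singular points of $\PP_\Delta$. There is a group $G\cong SL(2,\mathbb F_3)$ of symmetries of $\Delta$ which permutes the $24$ toric divisors simply transitively and acts freely on $Y$. The quotient $Y/G$ is a Calabi--Yau three-fold with fundamental group $G$ and $h^{1,1}=h^{2,1}=1$.

Let $D$ be the intersection of $Y$ with one toric divisor, and put
$$H=-K_{\PP_\Delta}|_Y=\sum_{g\in G}gD.$$
This is the pull-back of an ample divisor on $Y/G$, which we also denote by $H$.

\begin{lem}\label{lem:dP}
The surface $D$ is a smooth quartic del Pezzo surface, and $D|_D=-H|_D=K_D$. Consequently
$$H^2\cdot D=4,\qquad H\cdot D^2=-4,\qquad D^3=4,\qquad H^3=96.$$
\end{lem}
\begin{proof}
The six vertices $e_1\pm e_j$ of a facet generate its affine lattice. They identify the corresponding toric divisor with the normal variety
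$$\{x_1y_1=x_2y_2=x_3y_3\}\subset\PP^5,$$
and $D$ is its section by the hyperplane $\sum(x_i+y_i)=0$.

At a singular point of $D$ there would be $\lambda\neq0$ with $\sum\lambda_i=0$, and $c\in\CC$, such that $\lambda_ix_i=\lambda_iy_i=c$ for all $i$. If $c\neq0$, then $x_i=y_i$, and the $x_i$ are three non-zero numbers with equal squares and sum zero. This is impossible. If $c=0$, then two of the pairs $(x_i,y_i)$ vanish, and the equations force the third to vanish too.

So $D$ is a smooth intersection of two quadrics in $\PP^4$, and $H|_D=-K_D$. Adjunction gives $D|_D=K_D$. Finally, $H^3=24\,H^2\cdot D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}(2)]
Take $\beta=\frac12$. From $\ch(\cO_D)=D-\frac12D^2+\frac16D^3$ and Lemma \ref{lem:dP}, we find
$$(v_0,v_1,v_2,v_3)(\cO_D)=\Big(0,\ \frac1{24},\ 0,\ \frac1{576}\Big).$$
By Lemma \ref{lem:torsion}, $\cO_D$ satisfies $(\star)$ for $\alpha>\frac1{48}$. The $24$ surfaces $gD$ are distinct, so Lemma \ref{lem:descent} applies to $\rho:Y\to Y/G$. Thus $\rho_*\cO_D$ is stable of slope zero for $\alpha>\frac1{48}$, and it has $6v_3/v_1=\frac14$. It violates \eqref{eq:BMT} for $\frac1{48}<\alpha<\frac12$. It violates the weaker inequality $v_3<\frac32\alpha^2v_1$ for $\frac1{48}<\alpha\leq\frac16$.
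\end{proof}

\section{\textbf{A vector bundle solving the vbMA equation}}\label{sec:bundle}

We keep the notation of Section \ref{sec:CY}. The line bundle $\cO_Y(D)$ does not give a counterexample, because $\cO_Y$ destabilises it in the relevant range of $(\alpha,\beta)$. We therefore take a square root of it, by an equivariant form of the covering trick of Bloch and Gieseker \cite{BG71}.

\begin{lem}\label{lem:cover}
There are a smooth connected projective three-fold $Y'$ with a free action of $G$, a finite $G$-equivariant morphism $f:Y'\to Y$, and a line bundle $L$ on $Y'$ with the following properties. The divisor $\widetilde D=f^*D$ is smooth and connected, $L^{\otimes2}\cong\cO(\widetilde D)$, and $f^*:H^2(Y,\CC)\to H^2(Y',\CC)$ is an isomorphism.
\end{lem}
\begin{proof}
Take $m$ so large that $|2mH+D|$ separates $1$-jets along every $G$-orbit. Let $B_1,\dots,B_4$ be general members of this system. By the usual Bertini dimension count, $D+\sum_{g,j}gB_j$ has simple normal crossings. In particular, the $B_j$ have no common point, and they define a morphism $\psi:Y\to\PP^3$. Let $\mathrm{sq}:\PP^3\to\PP^3$ be the map which squares the coordinates, and put
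$$Y'=\{(y,(w_g))\in Y\times(\PP^3)^G:\ \mathrm{sq}(w_g)=\psi(g^{-1}y)\text{ for all }g\in G\}.$$
The group $G$ acts on $Y'$ through its action on $Y$ and by permuting the factors $\PP^3$. This action is free. Let $L$ be the pull-back of $\cO(1)$ from the factor $g=1$, tensored with $f^*\cO(-mH)$. Then $L^{\otimes2}\cong\cO(\widetilde D)$.

Locally, $Y'$ is obtained by adjoining square roots of equations of the divisors $gB_j$. So $Y'$ and $\widetilde D$ are smooth. The covering group $(\ZZ/2)^{72}$ is abelian, and it is generated by the inertia groups of the $gB_j$. Each $gB_j$ is ample and so meets $D$. Hence every generator has a fixed point on $\widetilde D$, and both $\widetilde D$ and $Y'$ are connected.

Let $\chi$ be a non-trivial character of the covering group. Let $B_\chi\neq\emptyset$ be the union of those $gB_j$ on whose inertia group $\chi$ is non-trivial. The $\chi$-component of $f_*\CC$ is the extension by zero of a local system on the smooth affine three-fold $Y\setminus B_\chi$. By Artin vanishing and Poincar\'e duality, it has no cohomology in degree two. This proves the last claim.
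\end{proof}

Put $X=Y'/G$. Then $H^2(X,\CC)=H^2(Y,\CC)^G$ is one-dimensional. We write $H$ also for the pull-backs of $H$ to $Y'$ and to $X$. Take
$$\beta=-\frac16,\qquad\alpha^2=\frac{56}{48^2}.$$
Then $\ch^\beta(L)=e^\xi$ with $\xi=\frac12\widetilde D+\frac16H$, and Lemma \ref{lem:dP} gives
\begin{equation}\label{eq:numbers}
v_1(L)=\frac9{48},\qquad2v_2(L)=\frac{56}{48^2},\qquad6v_3(L)=\frac{704}{48^3}>\frac{504}{48^3}=\alpha^2v_1(L).
\end{equation}
In particular, $L\in\mathcal T_\beta$ and $\nu(L)=0$.

\begin{lem}\label{lem:Lstable}
The line bundle $L$ satisfies $(\star)$.
\end{lem}
\begin{proof}
Let $A\neq0$ be a subobject. By \eqref{eq:sub}, $A$ is torsion-free and $0<v_1(A)\leq\frac9{48}$. If $A$ has rank at least two, then \eqref{eq:bog} gives $2v_2(A)\leq81/48^2<2\alpha^2$, and so $\nu(A)<0$.

If $A$ has rank one, then $A=L(-D')\otimes\mathcal I_W$, where $D'$ is an effective divisor and $\dim W\leq1$. Put $\delta=H^2\cdot D'/H^3$. There are three cases.
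\begin{itemize}
\item If $\delta\geq\frac1{24}$, then $v_1(A)\leq\frac7{48}$, and \eqref{eq:bog} gives $2v_2(A)\leq49/48^2<\alpha^2$.
\item If $0<\delta<\frac1{24}$, then $D'$ does not contain the prime divisor $\widetilde D$, and hence $H\cdot\widetilde D\cdot D'\geq0$. With the Hodge index theorem, this gives
$$2v_2(A)\leq\frac{H\cdot(\xi-D')^2}{H^3}\leq\alpha^2-\frac\delta3+\delta^2<\alpha^2.$$
\item If $\delta=0$, then $D'=0$, and $2v_2(A)<\alpha^2$ unless $W$ is finite.
\end{itemize}
In each case $\nu(A)<0$ or $A$ has finite colength.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}(3)]
Let $\rho:Y'\to X$ be the quotient map, and let $E=\rho_*L\otimes\cO(H)$. This is a vector bundle of rank $24$, and $\rho^*E=\bigoplus_gg^*L(H)$.

The line bundles $g^*L$ all have the same slope. They are pairwise non-isomorphic, because $H\cdot D^2<0\leq H\cdot D\cdot gD$ for $g\neq1$. So there are no non-zero maps between distinct ones, even outside a finite set. By Lemmas \ref{lem:descent} and \ref{lem:Lstable}, $\rho_*L$ is $\nu_{\alpha,-1/6}$-stable of slope zero. Tensoring with $\cO(H)$ shifts $\beta$ by one. Hence $E$ is $\nu_{\alpha,5/6}$-stable of slope zero, and it violates \eqref{eq:BMT} by \eqref{eq:numbers}.

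The bundle $\rho^*E$ is polystable, and a saturated subsheaf of the same slope is a sum of some of the $g^*L(H)$. Since $G$ permutes these summands transitively, $E$ is slope-stable. The divisor $H+D$ on $Y$ is nef, because it is trivial on $D$. Hence $H+\frac12D$ is ample, and so are $L(H)$ and $E$.

Finally, let $\eta$ be a normalised volume form on $X$. Then $\int_{Y'}\rho^*\eta=(2\pi)^3c_1(L(H))^3$. By Yau's theorem \cite{Yau78}, $L(H)$ has a metric whose curvature is a K\"ahler form $\omega$ with $\omega^3=\rho^*\eta$. Let $h$ be the direct image of this metric. Locally on $X$, $(E,h)$ is an orthogonal direct sum of $24$ Hermitian holomorphic line bundles, and $i\Theta_h=\mathrm{diag}(\omega_1,\dots,\omega_{24})$ with $\omega_r>0$ and $\omega_r^3=\eta$. Thus $h$ solves \eqref{eq:vbMA}. In a unitary frame adapted to this splitting, the left side of \eqref{eq:MApos} is
$$\sum_{r,s}ia_{rs}\wedge\overline{a_{rs}}\wedge(\omega_r^2+\omega_r\wedge\omega_s+\omega_s^2),$$
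which is positive for $a\neq0$. So $h$ is MA-positive.
\end{proof}

\end{document}
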